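\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Assertion}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\CCap}{Cap}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\Hm}{\mathcal H}

\begin{document}

\title[Collapsing with a lower scalar curvature bound]
{Locally collapsed three-manifolds\\ with a lower scalar curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C20, 53C23; Secondary 53C21, 57K32}
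\keywords{collapsing, scalar curvature, graph manifolds, hyperbolic volume}

\begin{abstract}
We show that a closed orientable three-manifold with scalar curvature at
least $-6$, in which no ball of a certain universal radius has more volume
than the Weeks manifold, is a graph manifold or is isometric to the Weeks
manifold. This follows from a scale invariant collapsing theorem whose only
curvature assumption is an optimal local $L^{3/2}$ bound on the negative
part of the scalar curvature.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Shioya and Yamaguchi \cite{SY} proved that a closed orientable
three-manifold with sectional curvature $K\ge -1$ and small volume is a
graph manifold, unless it has small diameter and finite fundamental group.
We study the same question when only the scalar curvature $R$ is bounded
below, and only the volumes of balls of a fixed radius are bounded above.

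Throughout, $M$ is a closed connected orientable Riemannian three-manifold,
and $B(p,r)$ is an open metric ball. We call $M$ a {\em graph manifold} if
finitely many disjoint tori cut it into Seifert fibered spaces. Let
$v_W=0.9427\ldots$ be the volume of the Weeks manifold, the smallest
orientable hyperbolic three-manifold.

\begin{thm}\label{thm:main}
There is a universal number $r_0$ with the following property. If $R\ge -6$
and $\vol B(p,r_0)\le v_W$ for every $p\in M$, then either
\begin{enumerate}
\item $M$ is a graph manifold, or
\item $M$ is isometric to the Weeks manifold.
\end{enumerate}
\end{thm}

All graph manifolds occur, since they collapse with $|K|\le1$ \cite{CG}.

Theorem \ref{thm:main} comes from a scale invariant statement with no
pointwise curvature bound. Write $f_\pm=\max\{\pm f,0\}$, and for a
measurable set $A$ put
\[
   m(A):=\int_A (R_-/6)^{3/2}\,d\vol .
\]
A {\em scale function} is a positive $1$-Lipschitz function $\rho$ on $M$.
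If $M$ is irreducible, we allow any positive function, even a discontinuous
one. We write $B_p:=B(p,\rho(p))$.

\begin{thm}\label{thm:scale}
There is a universal $\epsilon_0>0$ such that $M$ is a graph manifold
whenever some scale function satisfies
\[
  \vol B_p\le\epsilon_0\,\rho(p)^3,\qquad m(B_p)<v_W
  \qquad\text{for every } p\in M.
\]
The constant $v_W$ is optimal.
\end{thm}

More generally, the volume $v(J)$ of each hyperbolic piece $J$ in the
geometric decomposition of $M$ is accounted for by a single ball.

\begin{thm}\label{thm:piece}
There are universal $\epsilon_0\in(0,1/2)$ and $C_0>0$ with the following
property. Let $V\ge1$ and $0<\epsilon\le\epsilon_0V^{-2}$, and suppose that
some scale function satisfies
\[
  \vol B_p\le\epsilon\,\rho(p)^3,\qquad m(B_p)\le V
  \qquad\text{for every } p\in M.
\]
Then for each hyperbolic piece $J$ of $M$ there is a point $p$ with
\[
   v(J)\le m(B_p)+C_0\epsilon .
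\]
If $V=1$, there is a point $p$ with $v(J)\le m(B_p)$.
\end{thm}

The order $V^{-2}$ is optimal, and the error term cannot be omitted for
$V\ge 2.03$ (Remark \ref{rem:sharp}).

The theorem of \cite{SY} has been strengthened before in three ways, and its
exceptional case has been removed by Perelman's work. First, the sectional
curvature bound may be local. This is Theorem 7.4 of Perelman \cite{Pe},
proved in various forms in \cite{SY,BBBMP,CaoGe,MT,KL}. Second, Gromov's
isolation theorem \cite{Gr82} and geometrization show that $M$ is a graph
manifold if $\Ric\ge-2$ and all unit balls have small volume. Third,
Perelman's volume inequality and \cite{GMM,Mil} show that $M$ is a graph
manifold if $R\ge-6$ and the {\em total} volume is less than $v_W$. For
closed manifolds, Theorem \ref{thm:scale} contains all three (see Section
\ref{sec:app}). It retains the locality of the first two together with the
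scalar curvature hypothesis and the sharp constant of the third. Even the
case where $R\ge-6$ and all unit balls have small volume appears to be new.

Gromov's conjectured bound for the simplicial volume by
$\int_M R_-^{n/2}$ has recently been announced in all dimensions \cite{OA}.
That bound is global, whereas our hypotheses bound neither $\vol(M)$ nor
$m(M)$. The macroscopic results of Guth \cite{Gu} and Braun and Sauer
\cite{BS} concern balls in the universal cover, which we do not control.

Under our hypotheses the Bishop--Gromov inequality and Alexandrov limit
spaces are not available, and we argue as follows. After a conformal change,
we enclose each collapsed ball in a $\mu$-bubble in the sense of Gromov
\cite{Gr4,CL}. It is bounded by spheres and tori of small area and small
$\int H_-^2$, where $H$ is the mean curvature. Filling these in conformally
and applying Perelman's inequality, we bound the hyperbolic volume of the
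bubble. If no bubble accounts for $J$, Papasoglu's method of almost minimal
separating sets \cite{Pa} yields a covering that is incompatible with the
volume class of $J$, as in Gromov's vanishing theorem \cite{Gr82}. Coverings
were used for a similar purpose in \cite{BBBMP}. When $M$ is reducible we
must first cut it along minimal spheres, whose areas are not controlled. We
handle them by giving the separating set a fixed penalty for each sphere it
touches, so that locally it touches at most two.

Section \ref{sec:vol} contains a volume inequality for manifolds bounded by
spheres and tori, and Section \ref{sec:local} constructs the bubbles. In
Section \ref{sec:decomp} we reduce Theorem \ref{thm:piece} to a lemma that
involves no curvature. Section \ref{sec:cover} prepares the proof of that
lemma, which is given in Section \ref{sec:key}. Theorems \ref{thm:main} and
\ref{thm:scale} are deduced in Section \ref{sec:sharp}, and Section
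\ref{sec:app} treats local pointwise curvature bounds.

The argument uses geometrization, so it gives no new proof of it. We have not
tried to optimize $r_0$ or $\epsilon_0$, and we do not know whether the
Lipschitz condition on $\rho$ can be dropped for reducible $M$.

\section{Hyperbolic volume and mean curvature of the boundary}\label{sec:vol}

Let $X$ be a compact orientable three-manifold whose boundary consists of
spheres and tori, and let $\CCap(X)$ be obtained by filling the spheres with
balls. The {\em hyperbolic pieces} of $X$ are those in the JSJ
decompositions of the prime summands of $\CCap(X)$, and $v(X)$ is the sum of
their hyperbolic volumes. Let $v_3=1.0149\ldots$ be the volume of the regular
ideal tetrahedron. We use the following known facts.

\begin{enumerate}
\item[(V1)] $v(X)/v_3$ is the simplicial volume of $\CCap(X)$. The invariant
$v$ is additive under connected sum and under gluing along incompressible
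tori, and does not increase under Dehn filling \cite{Gr82,So,Th}. It is
multiplied by two when $X$ is doubled along all its boundary spheres or along
all its boundary tori. (Compressible tori belong to solid torus summands.)
\item[(V2)] If $Y$ is closed and orientable with $R\ge-6$, then
$\vol(Y)\ge v(Y)$, and equality implies $K\equiv-1$
(\cite{Pe}; see \cite[Theorems 3.1 and 7.1]{AST}).
\item[(V3)] A complete orientable hyperbolic three-manifold has volume at
least $v_W$, with equality only for the Weeks manifold \cite{GMM,Mil}. If it
is noncompact, its volume is at least $2v_3$ \cite{CM}.
\item[(V4)] A closed orientable three-manifold without hyperbolic pieces is a
graph manifold. This is geometrization \cite{Pe,MT}, together with the fact
that connected sums of graph manifolds are graph manifolds.
\end{enumerate}

For a compact Riemannian three-manifold $X$, put
\[
  Q_X(f):=\int_X\bigl(8|\nabla f|^2+Rf^2\bigr)+2\int_{\partial X}Hf^2,
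\]
where $H=2$ for the Euclidean unit ball. The quantities $Q_X(f)$,
$\|f\|_{L^6(X)}$ and $\|f\|_{L^4(\partial X)}$ do not change when $(g,f)$ is
replaced by $(u^4g,f/u)$. The first lemma is a variant of the smoothing of
corners in \cite{Miao,AST}.

\begin{lem}\label{lem:corner}
Let a closed orientable three-manifold $Y$ be obtained from compact
Riemannian manifolds $X_j$ by gluing boundary components isometrically.
\begin{enumerate}
\item If $a\ge0$ and $Q(f):=\sum_jQ_{X_j}(f)\ge-6a^{2/3}\|f\|_6^2$ for every
Lipschitz function $f$ on $Y$, then $v(Y)\le a$.
\item If $Y$ is the double of a manifold with minimal boundary, then its
metric is a uniform limit of smooth reflection invariant metrics whose scalar
curvatures converge to $R$ in $L^{3/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Near $\partial X_j$ write the metric as $dt^2+g_t$, so that
$\tr_{g_0}\dot g_0=-2H$. Fix a smooth function $\eta$ equal to $1$ near $0$
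and to $0$ on $[1,\infty)$. Put $\chi(t)=t\eta(t/\delta)$, and replace $g_t$
by $g_t-\chi(t)\dot g_0$. As $\delta\to0$, the only unbounded term in the
scalar curvature comes from $-\tr\ddot g_t$. Thus the scalar curvature changes
only where $t\le\delta$, and there by $-2H\chi''+O(1)$. Note that
$\int_0^\delta(-\chi'')=1$ and $\int_0^\delta|\chi''|=O(1)$. The boundaries
are now totally geodesic, so the glued metric is $C^{1,1}$. We mollify it,
with arbitrarily small error in $W^{2,4}$. If $H=0$, averaging under the
reflection proves (2).

In general, the $L^1(\partial X_j)$ norm of $f^2(t,\cdot)-f^2(0,\cdot)$ is
$O(\delta^{1/3})\|f\|_6\|\nabla f\|_2$ for $t\le\delta$. Hence the form
$Q_\delta$ of the smooth metric satisfies
\[
 |Q_\delta(f)-Q(f)|\le o(1)\|f\|_{W^{1,2}}^2
 \le o(1)\bigl(Q(f)+C\|f\|_6^2\bigr),
\]
with $C$ independent of $\delta$ and $f$. So its Yamabe constant is at least
$-6a^{2/3}-o(1)$. It suffices to treat connected $Y$, by H\"older's
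inequality. If the Yamabe constant is negative, the conformal metric with
$R=-6$ has volume at most $a+o(1)$. Otherwise there is a metric with $R\ge0$
and arbitrarily small volume. Now apply (V2).
\end{proof}

The next lemma allows boundaries of negative mean curvature. Volume
inequalities for minimal boundaries and for mean convex spheres are found in
\cite{AST} and \cite{Mc}, respectively. A different conformal filling is used
in \cite{HM}.

\begin{lem}\label{lem:fill}
There is a universal $w_0>0$ with the following property. Let $\Omega$ be a
compact orientable Riemannian three-manifold bounded by spheres and tori, with
$w:=\int_{\partial\Omega}H_-^2\le w_0$. Then
\begin{equation}\label{eq:fill}
   v(\Omega)\le m(\Omega)+w/8 .
\end{equation}
If the right hand side is less than $2v_3$, then $v(\Omega)\le m(\Omega)$.
\end{lem}

\begin{proof}
We may assume that $\Omega$ is connected. We claim that every Riemannian
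sphere or torus $\Sigma$ is the boundary of a Riemannian ball or solid torus
$X$ with
\begin{equation}\label{eq:trace}
   Q_X(f)\ge c_0\|f\|^2_{L^4(\Sigma)},
\end{equation}
where $c_0>0$ is universal. By conformal invariance, only the conformal class
of $\Sigma$ matters. For a sphere, take the Euclidean unit ball and use the
Sobolev trace inequality. A torus is conformal to a flat one whose shortest
closed geodesic has length $2\pi$. Its lattice then has a basis $(2\pi,0)$,
$(\alpha,l)$ with $l\ge\sqrt3\pi$. Let $X$ be $D^2\times[0,l]$ with its ends
identified by the rotation through $\alpha$. Cut $X$ into cylinders of lengths
in $[1,2]$. On each of them the trace inequality bounds
$(\int_\Sigma f^4)^{1/2}$ by a universal multiple of
$8\int|\nabla f|^2+2\int_\Sigma f^2$. Summing gives \eqref{eq:trace}.

Put $w_0=c_0^2/4$. For each component $\Sigma$ of $\partial\Omega$ and its
filling $X$, H\"older's inequality gives
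\begin{equation}\label{eq:absorb}
  Q_X(f)+2\int_\Sigma Hf^2\ge0,\qquad
  \int_\Omega Rf^2\ge-6\,m(\Omega)^{2/3}\|f\|^2_{L^6(\Omega)},
\end{equation}
where $H$ is the mean curvature of $\partial\Omega$. By Lemma
\ref{lem:corner}, the manifold $Y_0$ obtained by filling all the components
satisfies $v(Y_0)\le m(\Omega)$. This proves the lemma if there are no tori.

Otherwise let $T$ be the union of the tori. Fill the spheres as before, and
attach to $T$ a cylinder conformal to a flat product $T\times[0,l]$. We
compute on the cylinder in the flat metric, and write
$\alpha=\|f\|_6$ and $\beta=\|\nabla f\|_2$ for the norms there. Then
\[
  \int_{T\times0}f^4\le\int\bigl(4|f|^3|\nabla f|+f^4/l\bigr)
  \le4\alpha^3\beta+l^{-2/3}\area(T)^{1/3}\alpha^4 .
\]
So, as $l\to\infty$, the form of the cylinder plus the term $2\int_THf^2$ of
$Q_\Omega$ is at least
\[
  8\beta^2-4w^{1/2}\alpha^{3/2}\beta^{1/2}-o(1)\alpha^2
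  \ge-6\bigl(w/8+o(1)\bigr)^{2/3}\alpha^2 ,
\]
the minimum being taken at $\beta=w^{1/3}\alpha/4$. Let $Y$ be the double of
the resulting manifold along $T\times\{l\}$. By \eqref{eq:absorb} and
H\"older's inequality for sums, Lemma \ref{lem:corner} applies to $Y$ with
$a=2m(\Omega)+w/4+o(1)$. Since $v(Y)=2v(\Omega)$, we obtain \eqref{eq:fill}.

Finally, if $v(\Omega)<2v_3$, all hyperbolic pieces of $\Omega$ are closed by
(V3). They are then prime summands of $Y_0$ as well, and
$v(\Omega)\le v(Y_0)\le m(\Omega)$.
\end{proof}

\section{Local structure}\label{sec:local}

In the next two lemmas, $(Y,g)$ is a closed orientable three-manifold with an
isometric involution $\sigma$, and $A\subset Y$ is a compact invariant set
meeting every component. We first turn an integral curvature bound into a
pointwise one, without shortening distances and with arbitrarily small
increase of $m$.

\begin{lem}\label{lem:conf}
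For every $a>m(A)$ there is a smooth invariant metric $\tilde g\ge g$ with
\[
 \tilde R\ge-6\ \text{ on }A,\qquad m_{\tilde g}(A)\le a,\qquad
 \vol_{\tilde g}(A)^{2/3}\le a^{2/3}+\vol_g(A)^{2/3}.
\]
\end{lem}

\begin{proof}
Choose a smooth invariant $\phi>0$ with $6\phi\ge R_-$ on $A$ and
$\int_Y\phi^{3/2}\le a$. The constants $(1+\min\phi)^{1/4}$ and
$(1+\max\phi)^{1/4}$ are a subsolution and a supersolution of
\begin{equation}\label{eq:pde}
   -8\Delta u=6(1+\phi-u^4)u .
\end{equation}
Monotone iteration gives a smooth invariant solution $u>1$. Put
$\tilde g=u^4g$ and $\theta=u^4-1$. On $A$ we have
$\tilde Ru^4=R+6\phi-6\theta\ge-6\theta$. Hence $\tilde R\ge-6$ there, and
$m_{\tilde g}(A)\le\int_Y\theta^{3/2}$.

Multiply \eqref{eq:pde} by $\theta^{1/2}/u=(u^2-u^{-2})^{1/2}$ and integrate.
As this is an increasing function of $u$, the left hand side is nonnegative.
Thus $\int\theta^{3/2}\le\int\phi\,\theta^{1/2}$, and H\"older's inequality
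gives $\int\theta^{3/2}\le a$. The last estimate is Minkowski's inequality for
$\vol_{\tilde g}(A)=\int_A(1+\theta)^{3/2}$.
\end{proof}

\begin{lem}\label{lem:bubble}
Let $L\ge32$ and $W:=\{d(\cdot,A)\le L\}$. Suppose that $R\ge-6$ on $W$ and
$\vol(W)\le a\le L/12$. Then there is a smooth compact invariant domain
$\Omega$ with $A\subset\interior\Omega$ and $\Omega\subset W$, bounded by
spheres and tori, such that
\[
  \area(\partial\Omega)\le36\,a/L,\qquad
  \int_{\partial\Omega}H_-^2\le(32/L)^3a .
\]
\end{lem}

\begin{proof}
Smoothing $3d(\cdot,A)/L-3/2$, we get an invariant function $t$ with
$|\nabla t|\le4/L$, with $t<-1$ on $A$ and $t>1$ outside $W$, and with regular
values $\pm1$. Let $\xi$ be a smooth vector field with $|\xi|\le1$ that equals
$\nabla t/|\nabla t|$ on $\{t=\pm1\}$. Put $\lambda=32/L$. Choose a smooth odd
function $\psi$ on $\R$ with $0\le\psi'\le\frac\pi2(1+\psi^2)$ that equals
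$\tan(\pi s/2)$ on $[-s_0,s_0]$. Here $s_0\in(1/2,1)$ is so close to $1$ that
$\lambda\psi(1)>\max|\dive\xi|$. Then $h:=\lambda\psi(t)$ satisfies
\begin{equation}\label{eq:h}
   |\nabla h|\le(\lambda^2+h^2)/4 .
\end{equation}

Let $\Omega$ minimize
$\mathcal A(\Omega):=\area(\partial\Omega)+\int_\Omega h$ among all sets of
finite perimeter in $Y$. Since
$\mathcal A(\Omega\cup\sigma\Omega)+\mathcal A(\Omega\cap\sigma\Omega)
\le2\mathcal A(\Omega)$, we may take $\Omega$ invariant. By the standard
regularity theory (see \cite{CL}), $\Omega$ is a smooth domain with $H=-h$.
By the divergence theorem for $\xi$, removing $\Omega\cap\{t>1\}$ or adding
$\{t<-1\}-\Omega$ would decrease $\mathcal A$ unless these sets are null.
Hence $\{t<-1\}\subset\Omega\subset\{t\le1\}$.

By the coarea formula, some level $\{t=s\}$ with $|s|<1/2$ has area at most
$4a/L$. We have $h\le\lambda$ on $\{t<s\}$ and $h\ge-\lambda$ on its
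complement. Comparison with $\{t<s\}$ therefore gives
\[
   \area(\partial\Omega)\le4a/L+\lambda a=36a/L\le3 .
\]
On a component $\Sigma$ of $\partial\Omega$, the second variation with unit
speed and the Gauss equation give, by \eqref{eq:h},
\[
  2\pi\chi(\Sigma)\ge\int_\Sigma\Bigl(\frac R2+\frac34h^2-|\nabla h|\Bigr)
  \ge-\frac{13}4\area(\Sigma)>-4\pi .
\]
Being orientable, $\Sigma$ is a sphere or a torus.

Finally, comparison with $\Omega\cap\{t<s\}$ gives, for almost every $s$,
\[
  \area(\partial\Omega\cap\{t>s\})+\int_{\Omega\cap\{t>s\}}h
  \le\area(\Omega\cap\{t=s\}).
\]
Multiply by $(\lambda^2\psi^2)'(s)$ and integrate over $s>0$. The coarea
formula and \eqref{eq:h} yield
\[
  \int_{\partial\Omega}h_+^2+\int_\Omega h_+^3\le2\int_\Omega h_+|\nabla h|
  \le\frac12\int_\Omega(\lambda^2h_++h_+^3).
\]
Since $H_-=h_+$ and $\lambda^2h_+-h_+^3\le\lambda^3$, the proof is complete.
\end{proof}

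Now let $N$ be a compact connected orientable Riemannian three-manifold whose
double $DN$ has a smooth metric. For $\Omega\subset N$, let $D\Omega$ be its
preimage in $DN$. If $\partial N=\emptyset$, a double consists of two disjoint
copies.

\begin{thm}\label{thm:local}
There are universal $\epsilon_1,C_1>0$ with the following property. Let
$V\ge1$ and $0<\epsilon\le\epsilon_1V^{-2}$, and let a ball in $N$ satisfy
\[
  \vol B(p,\rho)\le\epsilon\rho^3,\qquad m(B(p,\rho))<\mu\le1.01\,V .
\]
Then there is a compact connected domain $\Omega\subset\{d(p,\cdot)\le\rho/2\}$
whose frontier $F$ in $N$ is a smooth surface transversal to $\partial N$,
such that
\begin{enumerate}
\item $B(p,\rho/4)\subset\Omega-F$ and $\area(F)\le C_1\epsilon\rho^2;$
\item each component of $F$ is a sphere, a torus, a disk or an annulus$;$
\item $v(D\Omega)\le2\mu+C_1\epsilon$, and $v(D\Omega)\le2\mu$ if $V=1$.
\end{enumerate}
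\end{thm}

\begin{proof}
Rescale so that $\epsilon\rho^3=V$. Then
$V/\rho=\epsilon\rho^2\le\epsilon_1^{1/3}$. Let $A$ and $A'$ be the doubles of
the closed balls about $p$ of radii $\rho/4$ and $\rho/2$. Lemma
\ref{lem:conf} gives a reflection invariant metric $\tilde g\ge g$ on $DN$ with
$\tilde R\ge-6$ on $A'$, $m_{\tilde g}(A')\le2\mu$ and
$\vol_{\tilde g}(A')\le6V$. The $\rho/4$-neighborhood of $A$ for $\tilde g$
lies in $A'$. So for small $\epsilon_1$, Lemma \ref{lem:bubble} applies to
$\tilde g$ and $A$, with $L=\rho/4$ and $a=6V$. It gives an invariant domain
$\Omega^*\subset A'$ whose boundary has area at most $C_1\epsilon\rho^2$ and
$\int H_-^2\le C_1\epsilon$, both measured with $\tilde g$. Its area for $g$
is no larger.

Along $\partial N$ the outward normal of $\Omega^*$ is fixed by the
reflection, so $\partial\Omega^*$ meets $\partial N$ orthogonally. Let $\Omega$
be the component of $\Omega^*\cap N$ containing $p$. Then (1) holds. Since
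$D\Omega$ is a union of components of $\Omega^*$, the double of $F$ consists of
spheres and tori, which gives (2). For (3), apply Lemma \ref{lem:fill} to
$(D\Omega,\tilde g)$, taking $\epsilon_1$ so small that
$C_1\epsilon_1\le w_0$ and $2.02+C_1\epsilon_1<2v_3$.
\end{proof}

\section{Decomposition}\label{sec:decomp}

Fix a hyperbolic piece $J$ of $M$. By Meeks and Yau \cite{MY}, there are
finitely many disjoint embedded minimal spheres and projective planes in $M$
which generate $\pi_2(M)$ as a $\pi_1(M)$-module, a projective plane being
represented by its double cover. Cut $M$ along them and fill the boundary
spheres with balls. The resulting closed manifolds have trivial $\pi_2$, so
they are irreducible by the Poincar\'e conjecture. Moreover $M$ is their
connected sum with copies of $S^1\times S^2$ and $\R P^3$. Thus one of them,
say $P$, has $J$ as a piece.

We regard $J$ as a compact submanifold of $P$ bounded by incompressible tori;
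possibly $J=P$. The closed balls added to form $P$ are called {\em holes}. Let
$N$ be the complement of their interiors, with the metric coming from $M$. It
has minimal boundary. If $M$ is irreducible, we take $N=P=M$.

\begin{defn}\label{def:cut}
A compact connected three-dimensional submanifold $E\subset P$ is
{\em elementary} if the image of $\pi_1(E)$ in $\pi_1(P)$ is cyclic (possibly
trivial), or is conjugate into the fundamental group of a component of
$P-\interior J$. It is a {\em cutting domain} if either
\begin{enumerate}
\item[(a)] $E$ is a three-ball, and $\partial E$ meets the union of the holes
in at most two properly embedded disks; or
\item[(b)] $E$ is elementary, and $\partial E$ meets no hole.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:tori}
If a compact connected $E\subset P$ is bounded by tori and $v(E)<v(J)$, then
$E$ is elementary.
\end{lem}

\begin{proof}
Let $T\subset\partial E$ be a torus with a compressing disk $D$ in $P$. As $P$
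is irreducible, either $T$ bounds a solid torus, or it bounds a domain $C$ such
that $C\cup(D\times I)$ is a ball $B$. If $E$ lies in that solid torus or in
$C$, we are done. In the second case we may thus assume that $C$ is a component
of the closure of $P-E$. Replace $C$ by a solid torus whose meridian meets
$\partial D$ once. This replaces $B$ by another ball. We obtain a new embedding
of $P-\interior C$ in $P$, which differs from the inclusion only inside $B$ and
is therefore homotopic to it. Now $T$ bounds a solid torus outside $E$, and so
does every boundary torus that did before.

Repeating this, we may assume that every compressible boundary torus bounds a
solid torus outside $E$. Let $E^+$ be the union of $E$ and these solid tori.
By (V1), $v(E^+)\le v(E)<v(J)$. The boundary of $E^+$ is incompressible in $P$,
so after an isotopy it is disjoint from $J$. If $J\subset E^+$, then (V1) would
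give $v(E^+)\ge v(J)$. Hence $E^+$ lies in $P-J$.
\end{proof}

\begin{lem}\label{lem:cut}
Let $\Omega\subset N$ be a compact connected domain whose frontier $F$ is
transversal to $\partial N$ and consists of spheres, tori, disks and annuli.
If $v(D\Omega)<2v(J)$, then $\Omega$ lies in a cutting domain $E$ with
$\partial E\cap N\subset F$.
\end{lem}

\begin{proof}
The circles of $\partial F$ bound disjoint disks in the holes, which divide the
holes into balls. Let $\hat\Omega$ be the union of $\Omega$ and those balls
that are attached along components of $S:=\Omega\cap\partial N$. Each
component of $\partial\hat\Omega$ is either a torus in $\interior N$ or a
sphere containing at most two of the disks. If one of these spheres bounds a
ball containing $\hat\Omega$, that ball is a cutting domain of type (a).

Otherwise all these spheres bound balls outside $\hat\Omega$. Adding them, we
get a domain $E\simeq\CCap(\hat\Omega)$ bounded by tori of $F$. By Lemma
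\ref{lem:tori}, it remains to show that $2v(E)\le v(D\Omega)$. Form $\Omega'$
by attaching to $\Omega$ a copy of $D^2\times I$ along each annulus of $F$, and
a half-ball along each disk of $F$. Then $S$ extends to a union $S'$ of
boundary spheres of $\Omega'$, and $\CCap(\Omega')\simeq E$. The double of
$\Omega'$ along $S'$ has $v=2v(E)$. It is obtained from $D\Omega$ by filling
some boundary components with solid tori and balls, so (V1) gives the
inequality.
\end{proof}

The remaining ingredient will be established in Sections \ref{sec:cover} and
\ref{sec:key}.

\begin{lem}\label{lem:key}
Give $N$ any continuous Riemannian metric. Let $r$ be a function on $N$ with
positive infimum, and assume that $r$ is constant if there are holes. Then
for some $p\in N$ there is no cutting domain $E$ with
\begin{equation}\label{eq:key}
  B(p,r(p))\subset\interior E,\qquad
  \area(\partial E\cap N)\le10^{-5}r(p)^2 .
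\end{equation}
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:piece} assuming Lemma \ref{lem:key}]
Put $C_0=8C_1$, and take $\epsilon_0<1/2$ with $16\epsilon_0\le\epsilon_1$ and
$64C_1\epsilon_0\le10^{-5}/25$.

Suppose first that $\rho$ is $1$-Lipschitz. Then $m(B_p)$ is continuous in $p$.
Let $\mu_0$ be its maximum. If the theorem fails, there is
$\mu\in(\mu_0,1.01V]$ such that
\begin{equation}\label{eq:contra}
   v(J)>\mu+C_0\epsilon,\qquad\text{or}\qquad V=1\ \text{ and }\ v(J)>\mu .
\end{equation}
The natural map $N\to M$ is a local isometry, injective on the interior. So the
pullback of $\rho$ is $1$-Lipschitz, and the intrinsic balls of $N$ satisfy the
same bounds for $\vol$ and $m$ as those of $M$. Put $\rho'=\rho/2$. By Lemma
\ref{lem:corner} (2), there is a nearby metric $g'$ on $N$ with smooth double,
for which $\rho'$ is $1$-Lipschitz and
\[
  \vol B(p,\rho'(p))\le16\epsilon\rho'(p)^3,\qquad m(B(p,\rho'(p)))<\mu
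\]
for every $p$. By Theorem \ref{thm:local}, \eqref{eq:contra} and Lemma
\ref{lem:cut}, each $B(p,\rho'(p)/4)$ lies in the interior of a cutting domain
$E$. The surface $\partial E\cap N$ has area at most $16C_1\epsilon\rho'(p)^2$,
and $\rho'\ge\rho'(p)/2$ on it. In the metric $(\rho')^{-2}g'$, its area is
therefore at most $64C_1\epsilon$. In that metric $\interior E$ contains the
ball of radius $\log(5/4)>1/5$ about $p$. This contradicts Lemma
\ref{lem:key} with $r=1/5$.

Suppose next that $M$ is irreducible and $\rho$ is arbitrary. Cover $M$ by
finitely many balls $B(p_i,\rho(p_i)/8)$, and put $\mu_0=\max_im(B_{p_i})$. For
each $p$ choose one of these balls containing it, and put $r(p)=\rho(p_i)/8$.
If \eqref{eq:contra} holds for some $\mu\in(\mu_0,1.01V]$, then the cutting
domain obtained from $B_{p_i}$ satisfies \eqref{eq:key}. This is again a
contradiction.
\end{proof}

\section{Coverings}\label{sec:cover}

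Let $\pi:\tilde P\to P$ be the universal covering, with deck group $G$. We need
a form of Gromov's vanishing theorem which detects only the piece $J$, and in
which four sets may meet provided that two of them carry the same label. The
cocycle below is modelled on the construction in \cite{BBFIPP}.

Given a $G$-set $X$, a {\em labelling} of $U\subset P$ is a locally constant
$G$-equivariant map $\pi^{-1}(U)\to X$. Labellings restrict to subsets, and
labellings of disjoint open sets combine to one of their union.

\begin{lem}\label{lem:label}
There is a nonempty $G$-set $X$ such that
\begin{enumerate}
\item every cutting domain has a labelling$;$
\item if $P$ is covered by finitely many labelled open sets, then at some point
of $\tilde P$ the labellings take at least four distinct values.
\end{enumerate}
\end{lem}

\begin{proof}
Let $J_i$ be the components of $\pi^{-1}(J)$. The hyperbolic structure of $J$
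makes each $\interior J_i$ an oriented copy of $\mathbb H^3$, and $G$ acts on
their union by orientation preserving isometries. Each component of
$\tilde P-\interior J_i$ contains exactly one boundary plane of $J_i$, and so
determines a parabolic point at infinity. Let $\Pi_i$ be the map on $\tilde P$
which is the identity on $\interior J_i$ and sends each such component to its
parabolic point. Define
\[
  c(x_0,\ldots,x_3):=\sum_i\Vol(\Pi_ix_0,\ldots,\Pi_ix_3),
\]
where $\Vol$ is the signed volume of a geodesic simplex.

At most one term is nonzero. Indeed, suppose that the four points $\Pi_ix_k$
are distinct, and let $j\ne i$. At most one $x_k$ lies in the component of
$\tilde P-\interior J_i$ containing $J_j$, and $\Pi_j$ is constant outside that
component. So the $j$-th term vanishes. Hence $c$ is a bounded alternating
$G$-invariant cocycle. It descends to the $G$-set $X_0$ obtained from
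$\tilde P$ by collapsing each component of $\pi^{-1}(P-\interior J)$ to a
point.

Let $X\supset X_0$ be the set of finitely additive probability measures on
$X_0$. Extend $c$ to $X$ by integrating its variables from the last to the
first, and then alternating. Both operations preserve the cocycle identity and
$G$-invariance, and the values on $X_0$ are unchanged. Cyclic subgroups of $G$
are amenable, so they fix points of $X$. The group of a component of
$P-\interior J$ fixes a point of $X_0$. This proves (1).

Take an oriented triangulation of $P$ with $J$ as a subcomplex. For an
equivariant map $\ell$ from the lifted vertices to $X$, let $I(\ell)$ be the
sum, over the three-simplices of $P$, of the value of $c$ on the labels of a
lift. Any two such maps give simplicial cocycles on $P$ that are cohomologous,
by the prism operator. So $I(\ell)$ is independent of $\ell$. For the quotient
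map $\tilde P\to X_0$, the simplices outside $J$ contribute zero. Those in $J$
give the signed volume of the straightened fundamental cycle of
$(J,\partial J)$, with boundary vertices at the cusps. This cycle has degree
one (see \cite[Chapter 6]{Th}), so $I(\ell)=v(J)>0$.

Given a covering as in (2), take the triangulation so fine that the closed star
of each vertex lies in a member. Label the lifts of the vertex by means of that
member. Since $I(\ell)\ne0$, some lifted simplex has four distinct labels. All
four are values of the labellings at its barycenter.
\end{proof}

The next lemma is the two-dimensional case of the argument of Papasoglu
\cite{Pa}, with variable radii as in Nabutovsky \cite{Na}. Let $\Hm^k$ denote
Hausdorff measure.

\begin{lem}\label{lem:width}
Let $Z\subset N$ be compact, and let $s$ be a function on $Z$ with positive
infimum such that $\Hm^2(Z\cap B(z,s(z)))\le s(z)^2/100$ for all $z\in Z$.
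Call a set small if it lies in some $B(z,s(z))$. Then $Z$ is covered by two
finite families, each consisting of pairwise disjoint small open subsets of
$N$.
\end{lem}

\begin{proof}
Eilenberg's inequality \cite[2.10.25]{Fe} bounds the integral of the
$\Hm^1$-measures of the level sets of a $1$-Lipschitz function by $4/\pi$ times
the $\Hm^2$-measure of its domain. So for each $z\in Z$ there is
$t_z\in(s(z)/2,s(z))$ such that $S_z:=Z\cap\{d(z,\cdot)=t_z\}$ has
$\Hm^1(S_z)<s(z)/30$.

Call a compact set $\Gamma\subset Z$ separating if $Z-\Gamma$ is covered by
finitely many disjoint small open sets. If $\Gamma$ is separating, so is
$(\Gamma-B(z,t_z))\cup S_z$. Starting with $\Gamma=Z$, finitely many such
replacements give a separating set of finite $\Hm^1$-measure. Choose a
separating $\Gamma$ whose measure is within $(\inf s)/30$ of the infimum. Then
\[
   \Hm^1(\Gamma\cap B(z,t_z))<s(z)/15\qquad\text{for all }z\in Z .
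\]
Hence $\Gamma$ misses some sphere about $z$ of radius less than $s(z)/2$. By
compactness, $\Gamma$ is a finite disjoint union of small compact sets. These
have disjoint small open neighborhoods, which form the second family.
\end{proof}

\section{Proof of Lemma \ref{lem:key}}\label{sec:key}

Suppose that every $p\in N$ has a cutting domain $E_p$ satisfying
\eqref{eq:key}. We shall construct a covering that violates Lemma
\ref{lem:label} (2). Put $r_*=\inf r$ and $\delta=10^{-4}r_*^2$.

Consider pairs $(Z,\mathcal B)$, where $Z\subset N$ is compact and $\mathcal B$
is a set of holes, which we call {\em active}. We require that $Z$ meet only
active holes, and that the open set
\[
    U_0:=P-\Bigl(Z\cup\bigcup_{b\in\mathcal B}b\Bigr)
\]
have a labelling. The {\em cost} of the pair is
$\Hm^2(Z)+\delta\,\#\mathcal B$. The two-skeleton of a smooth triangulation of
$N$, with all holes active, has finite cost. Fix a pair whose cost is within
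$10^{-5}r_*^2$ of the infimum.

\begin{ass}\label{ass:min}
For every $p\in N$ the following hold$:$
\begin{enumerate}
\item $\Hm^2(Z\cap B(p,r(p)))\le4\cdot10^{-4}r(p)^2;$
\item if $E_p$ meets an active hole, then $E_p$ is a ball, and each component
of $\pi^{-1}(E_p)$ meets at most two lifts of active holes.
\end{enumerate}
\end{ass}

\begin{proof}
Write $E=E_p$. Let $\mathcal I$ be the set of holes in $\interior E$, and let
$\mathcal C$ be the set of holes meeting $\partial E$. Thus
$\#\mathcal C\le2$. Put
\[
  Z':=(Z-\interior E)\cup(\partial E\cap N),\qquad
  \mathcal B':=(\mathcal B-\mathcal I)\cup\mathcal C .
\]
Then $Z'$ meets only holes of $\mathcal B'$. The corresponding open set lies in
the disjoint union of $\interior E$ and $U_0-E$, so it has a labelling.
Comparing costs, we get
\[
  \Hm^2(Z\cap\interior E)+\delta\,\#(\mathcal B\cap\mathcal I)
  \le2\cdot10^{-5}r(p)^2+\delta\,\#(\mathcal C-\mathcal B).
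\]
This implies (1).

If there are holes, then $r(p)=r_*$, and the first term on the right is less
than $\delta$. Hence $\#(\mathcal B\cap\mathcal I)\le\#(\mathcal C-\mathcal B)$.
In other words, at most $\#\mathcal C$ active holes meet $E$. If there is one
at all, then $\mathcal C\neq\emptyset$, so $E$ is of type (a) and lifts
homeomorphically. If $\#\mathcal C=2$, the two disks of $\partial E$ lie in
different holes, and the intersection of each hole with $E$ is connected. If
$\#\mathcal C=1$, only one active hole meets $E$, and the intersection has at
most two components. In both cases (2) follows.
\end{proof}

By (1), Lemma \ref{lem:width} applies to $Z$ with $s=r/5$. Let $\mathcal U_1$
and $\mathcal U_2$ be the resulting families. If there are no holes, their
members lie in cutting domains and can be labelled. With $U_0$ they form a
covering of multiplicity at most three, contrary to Lemma \ref{lem:label}.

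So assume that there are holes, and hence that $s$ is constant. As $G$ acts
freely on the set of lifted holes, we can choose an equivariant map
$\tilde b\mapsto x(\tilde b)$ from this set to $X$. For $b\in\mathcal B$, put
$b^+:=b\cup\{q\in N\mid d(q,\partial b)<\kappa\}$. Here $\kappa<s$ is so small
that these open sets are disjoint and lift homeomorphically. We label the lift
of $b^+$ containing $\tilde b$ by $x(\tilde b)$.

Each $u\in\mathcal U_1\cup\mathcal U_2$ lies in some $B(z,s)$. Put
$B_u:=B(z,2s)\subset E_z$. If $B_u$ meets no active hole, label it by
restriction from $E_z$. Otherwise $E_z$ is a ball, and $B_u$ lifts
homeomorphically. Choose a lift $\tilde B_u$ and a lifted active hole
$\tilde b$ meeting it, and label $\gamma\tilde B_u$ by $x(\gamma\tilde b)$ for
each $\gamma\in G$. Let $\tau:N^+\to N$ be the radial retraction of an open
collar neighborhood of $N$ in $P$. We label $u^+:=\tau^{-1}(u)$ by pulling back
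the labelling of $B_u$.

The sets $U_0$, $b^+$ and $u^+$ cover $P$. By Lemma \ref{lem:label}, their
labellings take four distinct values at some point $\tilde q$. Its image $q$
must lie in
\[
   U_0\cap b^+\cap u_1^+\cap u_2^+
\]
for some $b\in\mathcal B$ and $u_j\in\mathcal U_j$. We show that two of the
last three labels coincide. Applying the lift of $\tau$ does not change them,
so we may assume that $q\in N$.

Since $d(q,\partial b)<s$, both $B_{u_1}$ and $B_{u_2}$ meet $b$. Both are
contained in $B(q,3s)$. Hence the three labels have the form $x(\tilde b)$,
$x(\tilde b_1)$, $x(\tilde b_2)$, where $\tilde b$, $\tilde b_1$, $\tilde b_2$
are lifted active holes meeting the component of $\pi^{-1}(B(q,3s))$ through
$\tilde q$. As $B(q,3s)\subset E_q$, Assertion \ref{ass:min} (2) shows that two
of these holes are equal. This contradiction proves Lemma \ref{lem:key}, and
with it Theorem \ref{thm:piece}. \qed

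\section{Rigidity and sharpness}\label{sec:sharp}

\begin{proof}[Proof of Theorem \ref{thm:scale}]
By Theorem \ref{thm:piece} with $V=1$, a hyperbolic piece $J$ would satisfy
$v(J)\le m(B_p)<v_W$ for some $p$, contrary to (V3). So $M$ is a graph manifold
by (V4). The Weeks manifold, with $\rho$ a large constant, shows that $v_W$ is
optimal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\rho=\epsilon_0^{-1/3}$ and $r_0=\rho+1$. As $R\ge-6$ and $v_W<1$, Theorem
\ref{thm:piece} applies with $V=1$ and $\epsilon=\epsilon_0$. If $M$ is not a
graph manifold, it has a hyperbolic piece $J$, and for some $p$
\[
  v_W\le v(J)\le m(B(p,\rho))\le\vol B(p,\rho)\le\vol B(p,r_0)\le v_W .
\]
Thus the open set $\{\rho<d(p,\cdot)<r_0\}$ is empty. Since $M$ is connected,
$M=B(p,r_0)$, and $\vol(M)=v_W\le v(M)$. By (V2) and (V3), $M$ is isometric to
the Weeks manifold.
\end{proof}

\begin{rem}\label{rem:sharp}
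\begin{enumerate}
\item Take a closed hyperbolic manifold fibering over the circle, and the
associated finite cyclic covers. There is $a\ge1$ such that their balls of any
radius $\rho\ge1$ have volume at most $a\rho$. With $V=a\rho$ and
$\epsilon=a\rho^{-2}$ we have $\epsilon=a^3V^{-2}$, while the hyperbolic volumes
of the covers are unbounded. So the order $V^{-2}$ in Theorem \ref{thm:piece}
cannot be improved.
\item The hyperbolic Dehn fillings of the figure-eight knot complement have
volumes less than $2v_3$ and unbounded diameters. For any constant $\rho$, some
filling $J$ therefore has $m(B(p,\rho))<v(J)$ for all $p$. So the error term in
Theorem \ref{thm:piece} cannot be omitted when $V\ge2v_3$.
\end{enumerate}
\end{rem}

\section{Appendix: Collapsing at the curvature scale}\label{sec:app}

Kleiner and Lott \cite{KL} state Perelman's collapsing theorem in terms of the
sectional curvature scale. Its scalar analogue is
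\[
   \rho_R(p):=\sup\{\,r>0\mid R\ge-6r^{-2}\text{ on }B(p,r)\,\}.
\]
It is finite unless $R\ge0$, in which case $M$ is a graph manifold by (V2) and
(V4).

\begin{cor}\label{cor:local}
Each of the following conditions implies that $M$ is a graph manifold$:$
\begin{enumerate}
\item $R\ge-6$, and $\vol B(p,1)\le\epsilon_0$ for every $p;$
\item $\rho_R$ is finite, and $\vol B(p,\rho_R(p))\le\epsilon_0\rho_R(p)^3$ for
every $p;$
\item for every $p$ there is $r>0$ with $\Ric\ge-2r^{-2}$ on $B(p,r)$ and
$\vol B(p,r)\le\epsilon_0r^3/2$.
\end{enumerate}
\end{cor}

\begin{proof}
If a radius $r$ is admissible at $p$ in the definition of $\rho_R$, then
$r-d(p,q)$ is admissible at $q$ whenever it is positive. So $\rho_R$ is
$1$-Lipschitz. In (1) and (2), take $\rho=1$ and $\rho=\rho_R$ respectively.
Then $m(B_p)\le\rho(p)^{-3}\vol B_p\le\epsilon_0<v_W$, and Theorem
\ref{thm:scale} applies.

In (3) we may assume that $\Ric$ is not everywhere nonnegative. Let $\rho(p)$
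be the largest $r$ with $\Ric\ge-2r^{-2}$ on $B(p,r)$. This is again
$1$-Lipschitz. The hyperbolic unit ball has less than twice the volume of the
Euclidean one, so the Bishop--Gromov inequality gives
$\vol B_p\le\epsilon_0\rho(p)^3$. We conclude as before.
\end{proof}

Condition (3) includes collapsing under a local lower sectional curvature
bound, as in \cite[Theorem 7.4]{Pe} and the appendix of \cite{SY}, for closed
manifolds.

\end{document}
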